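# The matrix–vector complexity of von Neumann entropy and Schatten norms

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to logarithmic factors, how many adaptive matrix–vector products are needed to estimate the von Neumann entropy and the non-even Schatten norms of an $n\times n$ matrix. For entropy with additive error $\varepsilon$, the answer is $\min\{n,(n/\varepsilon)^{1/3}+1/\varepsilon\}$. For the Schatten $p$-norm with relative error $\varepsilon$, it is $\min\{n,(n/\varepsilon)^{1/(p+1)}+1/\varepsilon\}$.

The algorithm deflates the largest eigenvalues and estimates polynomial moments of the rest. Our main technical result is a converse to this strategy: a Haar unitary block of dimension $O(q\log n)$ prevents every $q$-query algorithm from distinguishing two eigenvalue distributions whose first $O(q\log n)$ moments agree.

## 1. Introduction

An algorithm accesses an unknown $A\in\mathbb R^{n\times n}$, $n\ge2$, through queries $v\mapsto Av$ and $v\mapsto A^Tv$. It may be randomized and adaptive, and it uses exact arithmetic. It must succeed with probability at least $2/3$ on every admissible input. Its cost is its worst-case number of queries.

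We study three problems, each with an exponent $\alpha$. None assumes a bound on the condition number.

- **(E) Entropy, $\alpha=1$.** Given $\rho\succeq0$ with trace one, estimate $H(\rho)=-\operatorname{tr}(\rho\log\rho)$ to additive error $\varepsilon$.
- **(S) Schatten norms, $\alpha=p/2$.** Fix $p>0$, not an even integer. Estimate $\|A\|_p=(\sum_i\sigma_i^p)^{1/p}$ to relative error $\varepsilon$.
- **(P) Fractional powers.** Fix a non-integer $\alpha>0$. Given $M\succeq0$, estimate $\operatorname{tr}M^\alpha$ to relative error $\varepsilon$.

### 1.1 New results

Put
$$\mathcal Q=\min\left\{n,\ (n/\varepsilon)^{1/(2\alpha+1)}+1/\varepsilon\right\}.$$

**Theorem 1.** For each of (E), (S) and (P) there are constants $c,C,\varepsilon_0>0$, depending only on $\alpha$, such that for all $n\ge2$ and $0<\varepsilon\le\varepsilon_0$ the query complexity lies between $c\,\mathcal Q/\log n$ and $C\,\mathcal Q\log n$.

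**Theorem 2.** In (S) and (P), approximation within any fixed constant factor already requires $\Omega(n^{1/(2\alpha+1)}/\log n)$ queries.

In particular, the nuclear norm has complexity $\widetilde\Theta(\min\{n,\sqrt{n/\varepsilon}\})$. The lower bounds for (S) also hold for symmetric inputs, by passing to $\left(\begin{smallmatrix}0&A\\A^T&0\end{smallmatrix}\right)$.

For the excluded integer values of $\alpha$, Hutch++ [3] solves (S) and (P) with $O(1/\varepsilon)$ queries. Thus, at fixed accuracy, the Schatten 2- and 4-norms cost $O(1)$ queries, while the Schatten 3-norm costs $\widetilde\Theta(n^{1/4})$.

We do not determine the logarithmic factors.

### 1.2 Best previous results

**Upper bounds.** The deflation method of Musco, Netrapalli, Sidford, Ubaru and Woodruff [2] solves (S) with $\widetilde O(n^{1/(p+1)}\varepsilon^{-\max\{3,1+1/p\}})$ products. They observed that deflation and polynomial approximation get stuck at $\sqrt n$ for the nuclear norm, and they went further by accessing individual rows. Bhattacharjee, Jayaram, Musco, Musco and Ray [1] improved the symmetric nuclear norm bound to $O(\sqrt n\,\varepsilon^{-1}\log n+\sqrt n\log^4n)$, as a corollary of their work on spectral densities.

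Entropy algorithms combine trace estimation with polynomial or rational approximation [2,4,5,6]. The best worst-case query bound I know for (E) at fixed accuracy is $\widetilde O(\sqrt n)$.

Theorem 1 lowers the entropy exponent to $1/3$ and improves the dependence on $\varepsilon$ for every non-even $p$. It also shows that the barrier observed in [2] applies to all matrix–vector algorithms.

**Lower bounds.** Trace estimation needs $\Omega(1/\varepsilon)$ queries [3,7]. For spectral sums, the main tool has been the block Krylov reduction of Chewi et al. [8]. Using it, Dereziński, Epperly and Meyer [9] prove an $\Omega(t)$ bound for functions that degree-$t$ polynomials cannot approximate to relative uniform error $\gamma$, provided $n\gtrsim t^6/\gamma^2$. Musco, Musco, Shah, Urschel and West [10] prove an $\Omega(1/\varepsilon)$ bound for spectral densities, provided $n\gtrsim\varepsilon^{-6}$. Neither theorem gives more than order $n^{1/6}$.

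The Schatten norm lower bounds of [11] and [12] concern non-adaptive sketches and algorithms without transpose access, respectively. I know of no earlier adaptive lower bound with the correct exponent of $n$ for any of our three problems.

### 1.3 Method

We take from [1] the idea of deflating only converged Ritz vectors and then estimating polynomial moments on the shorter spectral interval. We combine it with multilevel trace estimation [13] and a pointwise approximation bound.

The lower bound makes both steps expensive. A Haar block supplies too many eigenvalues to deflate, and the other eigenvalues come from distributions with matching moments. The block Krylov reduction is too lossy here. It grants a $q$-query algorithm about $q^2$ Krylov vectors, whereas our Haar block has dimension only about $q\log n$.

Integrals and densities on the unit circle are taken with respect to $d\theta/2\pi$. Two distributions on the circle are **$D$-matched** if their Fourier coefficients agree for $|k|\le D$. For $N\ge2$ and a continuous probability density $\mu$, let $\mathcal U(N,m,\mu)$ be the law of
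$$U=O\,\bigl(W\oplus\operatorname{diag}(z_1,\dots,z_m)\bigr)\,O^*.$$
Here $W$ is Haar in $\mathrm U(N-1)$, $O$ is Haar in $\mathrm U(N-1+m)$, each $z_i$ has density $\mu$, and all are independent.

**Theorem 3.** Suppose an algorithm makes $q\ge1$ adaptive complex queries to $U$ or $U^*$. Its acceptance probabilities under $\mathcal U(N,m,\mu_+)$ and $\mathcal U(N,m,\mu_-)$ differ by at most

1. $Cm\sqrt{q/N}$, for any $\mu_\pm$;
2. $Cm\bigl(2^{-D/q}+\sqrt q\,e^{-cN/q}\bigr)$, if $\mu_\pm$ are $D$-matched.

The constants are absolute.

Several ingredients have precedents. Moment-matched priors are standard in statistics [14], and a hybrid argument over Haar directions appears in quantum property testing [15]. Invariance of the unqueried part of a random matrix is used in [8,9,16]. The product formula in Lemma 6 is an adaptive version of the decomposition of Bourgade, Hughes, Nikeghbali and Yor [17].

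Throughout, $\|\cdot\|$ is the Euclidean or operator norm. After Section 2, constants may depend on $\alpha$.

## 2. Proof of Theorem 3

### 2.1 Reduction to one eigenvalue

Change the laws of $z_1,\dots,z_m$ from $\mu_+$ to $\mu_-$ one at a time. By invariance of $O$, the two ensembles at step $i$ can be written as
$$O\bigl(U'\oplus\operatorname{diag}(z_j)_{j\ne i}\bigr)O^*,\qquad U'\sim\mathcal U(N,1,\mu_\pm),$$
with $U'$ independent of everything else. Fix $O$ and the other $z_j$. Each query is then simulated by one query to $U'$ or its adjoint. So it suffices to treat $m=1$.

We may also fix the algorithm's randomness. We may assume $N\ge16q$, since otherwise both bounds are trivial.

### 2.2 The transcript

For the rest of this section, probabilities and expectations refer to a Haar matrix $U\in\mathrm U(N)$.

Each query reveals a pair $(v_t,y_t)$ with $Uv_t=y_t$. A forward query chooses $v_t$, and an adjoint query chooses $y_t$. By subtracting known components and replacing redundant queries, we may assume that $V_t=[v_1,\dots,v_t]$ and $Y_t=[y_1,\dots,y_t]$ have orthonormal columns. Write $V_t^\perp$ and $Y_t^\perp$ for the orthogonal complements of their ranges.

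Given the first $t$ pairs, $U$ restricts to a uniformly random unitary map $V_t^\perp\to Y_t^\perp$. This follows by induction. Such a map, or its inverse, sends a fixed unit vector to a uniform unit vector, and it is conditionally uniform between the remaining complements.

Define
$$\Phi_t(\zeta)=\det(I_N-\zeta Y_tV_t^*)=\det(I_t-\zeta V_t^*Y_t).$$
Suppose $|\zeta|\le1$ and $\Phi_t(\zeta)\ne0$. Define $S_t:Y_t^\perp\to V_t^\perp$ by
$$S_ty=\zeta(I-V_tV_t^*)w,\qquad w=(I-\zeta Y_tV_t^*)^{-1}y.$$
The sum $w=y+\zeta Y_tV_t^*w$ is orthogonal, so $\|w\|^2=\|y\|^2+|\zeta|^2\|V_t^*w\|^2$. Also $\|S_ty\|^2=|\zeta|^2(\|w\|^2-\|V_t^*w\|^2)$. Hence
$$\|y\|^2-\|S_ty\|^2=(1-|\zeta|^2)\|w\|^2.\tag{1}$$
In particular, $\|S_t\|\le1$, with strict inequality when $|\zeta|<1$.

### 2.3 An exact likelihood formula

**Lemma 4.** Let $S\in\mathbb C^{d\times d}$ with $\|S\|<1$. If $W$ is Haar in $\mathrm U(d)$ and $y$ is a uniform unit vector, then
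$$\mathbb E|\det(I-SW)|^{-2}=\mathbb E\,(1-\|Sy\|^2)^{-1}.$$

*Proof.* We have $\det(I-SW)^{-1}=\sum_{k\ge0}\operatorname{tr}\operatorname{Sym}^k(SW)$, uniformly in $W$. The symmetric powers are pairwise inequivalent irreducible representations of $\mathrm U(d)$. By Schur orthogonality, the left side equals
$$\sum_{k\ge0}\frac{\operatorname{tr}\operatorname{Sym}^k(S^*S)}{\dim\operatorname{Sym}^k(\mathbb C^d)}.$$
By Schur's lemma, $\mathbb E(yy^*)^{\otimes k}$ is the projector onto $\operatorname{Sym}^k(\mathbb C^d)$ divided by its dimension. So the $k$th term is $\mathbb E\|Sy\|^{2k}$. ∎

Drop the subscript when $t=q$, and put $T=V^*Y$. Given the transcript, draw an auxiliary uniform unit vector $y\in Y^\perp$. Define
$$\Psi(\zeta)=\zeta\operatorname{adj}(I-\zeta T)V^*y,\qquad Z(\zeta)=|\Phi(\zeta)|^2+\|\Psi(\zeta)\|^2.$$
Both $\Phi$ and $\Psi$ are polynomials of degree at most $q$. Let $\chi\in\{0,1\}$ indicate that the algorithm accepts.

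**Lemma 5.** For $|\zeta|<1$ we have $\mathbb E[1/Z(\zeta)]=1$. The acceptance probability under $\mathcal U(N,1,\mu)$ is
$$\lim_{r\uparrow1}\int \mathbb E\left[\frac{\chi}{Z(re^{-i\theta})}\right]\mu(\theta).\tag{2}$$

*Proof.* Let $F_\zeta(U)=(1-|\zeta|^2)|\det(I-\zeta U)|^{-2}$. Lemma 4 with $S=\zeta I$ gives $\mathbb EF_\zeta=1$.

Let $W:V^\perp\to Y^\perp$ be the unqueried restriction of $U$. Factoring out $I-\zeta YV^*$ gives
$$\det(I-\zeta U)=\Phi(\zeta)\det\nolimits_{V^\perp}(I-SW).$$
Lemma 4 and (1) therefore give
$$\mathbb E[F_\zeta\mid\text{transcript}]=\mathbb E_y\frac1{|\Phi(\zeta)|^2\|w\|^2}=\mathbb E_y\frac1{Z(\zeta)}.\tag{3}$$
The last step uses $V^*w=(I-\zeta T)^{-1}V^*y$. This proves the first claim.

By Weyl's integration formula, the eigenvalues of a Haar matrix have density $\frac1{N!}\prod_{i<j}|\lambda_i-\lambda_j|^2$. Apply this in dimensions $N$ and $N-1$. Since $\mathcal U(N,1,\mu)$ is conjugation invariant, its density with respect to Haar measure is
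$$F_\mu(U)=\sum_{j=1}^N\frac{\mu(\arg\lambda_j)}{\prod_{i\ne j}|\lambda_i-\lambda_j|^2}.$$
The Poisson kernel is an approximate identity. Hence $\int F_{re^{-i\theta}}(U)\mu(\theta)\to F_\mu(U)$ as $r\uparrow1$, whenever $U$ has distinct eigenvalues. All these functions of $U$ are probability densities, so Scheffé's lemma gives convergence in $L^1$. Multiply by $\chi$, take expectations, and use (3). ∎

### 2.4 The denominator is close to one

**Lemma 6.** For each fixed $|\zeta|\le1$,
$$\mathbb E|\Phi(\zeta)|^{-4}\le e^{16q/N},\qquad \Pr\bigl[|\Phi(\zeta)-1|>\tfrac1{20}\bigr]\le Ce^{-cN/q}.$$

*Proof.* The matrix determinant lemma gives
$$\Phi_{t+1}=\Phi_t\,(1-\xi_t),\qquad \xi_t=v_{t+1}^*S_ty_{t+1}.$$
Given the past, one of $v_{t+1},y_{t+1}$ is fixed and the other is uniform in dimension $d=N-t\ge N/2$. So $\xi_t$ is distributed as a coordinate of a uniform unit vector in $\mathbb C^d$, multiplied by a number in $[0,1]$.

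In particular $|\xi_t|<1$ almost surely, so by induction every $\Phi_t(\zeta)$ is nonzero. Conditionally on the past, $\xi_t$ is rotationally symmetric and $\mathbb E|\xi_t|^{2k}\le k!/(d)_k$. Here $(d)_k$ is the rising factorial.

Let $\lambda\in\mathbb C$ have integer modulus $a\le N/8$. The binomial series, rotational symmetry and Gauss's hypergeometric sum give
$$\mathbb E\bigl[|(1-\xi_t)^{-\lambda}|^2\bigm|\text{past}\bigr]\le\sum_{k\ge0}\frac{(a)_k^2}{k!\,(d)_k}=\prod_{j=1}^a\frac{d-j}{d-a-j}\le e^{a^2/(d-2a)}\le e^{4a^2/N}.$$
For $\ell=\sum_{t<q}\log(1-\xi_t)$, it follows that
$$\mathbb E\,e^{-2\operatorname{Re}(\lambda\ell)}\le e^{4qa^2/N}.$$
Since $\Phi=e^\ell$, taking $\lambda=2$ proves the first bound.

If $|\Phi-1|>1/20$, then $|\ell|\ge1/25$. Then $-2\operatorname{Re}(\lambda\ell)\ge a/25$ for some $\lambda\in\{\pm a,\pm ia\}$. By Markov's inequality this has probability at most $4\exp(4qa^2/N-a/25)$. Take $a=\lfloor N/(200q)\rfloor$. ∎

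**Lemma 7.** There is an event $\mathcal G$ of probability at least $1-Cqe^{-cN/q}$ on which $|Z(\zeta)-1|\le1/2$ for all $|\zeta|\le1$.

*Proof.* Call the $8q$th roots of unity the grid. By Bernstein's inequality and the maximum principle, a scalar or vector polynomial of degree at most $q$ has supremum norm on the disc at most twice its maximum on the grid.

By Lemma 6 and a union bound, $|\Phi-1|\le1/10$ on the disc except with probability $Cqe^{-cN/q}$. Fix such a transcript. Bernstein's inequality gives $|\Phi'|\le q/10$ on the circle.

For a grid point $\zeta$, let $B=(I-\zeta T)^{-1}V^*(I-YY^*)$. Since $|\zeta|=1$,
$$BB^*=(I-\zeta T)^{-1}(I-TT^*)(I-\bar\zeta T^*)^{-1}=(I-\zeta T)^{-1}+(I-\bar\zeta T^*)^{-1}-I.$$
Also $\operatorname{tr}(I-\zeta T)^{-1}=q-\zeta\Phi'/\Phi$. Hence
$$\|B\|_F^2=q-2\operatorname{Re}(\zeta\Phi'/\Phi)\le2q.$$

Put $d=N-q$. Any coordinate $u$ of $y$ in an orthonormal basis of $Y^\perp$ satisfies
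$$\mathbb Ee^{d|u|^2/2}=\sum_k\frac{(d/2)^k}{(d)_k}\le2.$$
Diagonalizing $B^*B$ and using convexity gives $\mathbb Ee^{d\|By\|^2/(4q)}\le2$. Thus $\Pr[\|By\|>1/5]\le2e^{-d/(100q)}$.

Take a union bound over the grid. Since $\Psi=\zeta\Phi By$, we get $\|\Psi\|\le0.22$ on the grid, and so $\|\Psi\|\le0.44$ on the disc. Therefore $0.81\le Z\le1.41$. ∎

### 2.5 Conclusion

Since $Z\ge|\Phi|^2$, Lemma 6 gives $\mathbb EZ^{-2}\le e^{16q/N}$. Together with $\mathbb EZ^{-1}=1$, this yields
$$\bigl|\mathbb E[\chi/Z]-\mathbb E\chi\bigr|\le(e^{16q/N}-1)^{1/2}\le C\sqrt{q/N}.$$
Part 1 follows from (2).

For part 2, put $J=\lfloor D/q\rfloor$ and
$$p_r(\theta)=\mathbb E\Bigl[\chi\,\mathbf 1_{\mathcal G}\sum_{j=0}^J\bigl(1-Z(re^{-i\theta})\bigr)^j\Bigr].$$
This is a trigonometric polynomial of degree at most $D$, so it has the same integral against $\mu_+$ and $\mu_-$. Use the geometric series on $\mathcal G$ and Cauchy–Schwarz on its complement. Uniformly in $r$ and $\theta$,
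$$\bigl|\mathbb E[\chi/Z(re^{-i\theta})]-p_r(\theta)\bigr|\le2^{-J}+\bigl(e\Pr[\mathcal G^c]\bigr)^{1/2}.$$
Now (2) and Lemma 7 prove part 2. ∎

## 3. Approximation lemmas

Let $f(x)=x^\alpha$ in (S) and (P), and let $f(x)=x\log x$ in (E). In every case $f(0)=0$ and $f(x)^2\le Cx^\alpha$ on $[0,4]$.

Put $x(\theta)=|1-e^{i\theta}|^2=2-2\cos\theta$. The Fourier coefficients $c_k=c_{-k}$ of $f(x(\theta))$ are classical. For powers,
$$c_k=-\frac{\Gamma(2\alpha+1)\sin\pi\alpha}{\pi}\cdot\frac{\Gamma(k-\alpha)}{\Gamma(k+\alpha+1)}\qquad(k\ge0).$$
For entropy, the series $\log x(\theta)=-\sum_{k\ne0}e^{ik\theta}/|k|$ gives $c_k=2/(k^3-k)$ for $k\ge2$. In both cases,
$$c_2\ne0,\quad\text{and for }k>\alpha\text{ the }c_k\text{ have one sign and }|c_k|\asymp k^{-1-2\alpha}.\tag{4}$$

We also use the Fejér kernel
$$J_d=\Bigl(\frac{\sin(d\theta/2)}{d\sin(\theta/2)}\Bigr)^2=\sum_{|k|<d}\frac{d-|k|}{d^2}\cos k\theta.$$
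It is a polynomial of degree $d-1$ in $x$. These two formulas and the inequality $1-\cos k\theta\le k^2x/2$ give
$$0\le J_d\le\min\{1,4/(d^2x)\},\qquad 1-J_d\le d^2x/2.\tag{5}$$

**Lemma 8.** For each integer $d\ge1$ there is a polynomial $P_d$ of degree at most $Cd$ such that, on $[0,4]$,
$$|f(x)-P_d(x)|\le C\min\{d^{-2\alpha},\ d^{-\alpha}x^{\alpha/2}\}.$$

*Proof.* The Fourier partial sum $f_d$ is a polynomial of degree at most $d$ in $x$. By (4), $|f-f_d|\le Cd^{-2\alpha}$.

For entropy, take $P_d=f_d-f_d(0)$. The error is at most $C\sum_{k>d}k^{-3}\min\{1,k^2x\}$. Bounding the minimum by $1$, or by $k\sqrt x$, gives the two estimates.

For powers, take $s=\lceil\alpha\rceil$ and $P_d=f_d\,(1-J_d^s)^s$. If $x\le d^{-2}$, then (5) gives $|P_d|\le Cd^{-2\alpha}(d^2x)^s\le Cx^\alpha$, so the error is at most $Cx^\alpha$. If $x\ge d^{-2}$, the error is at most $|f-f_d|+sx^\alpha J_d^s\le Cd^{-2\alpha}$. In each range this implies the claim. ∎

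**Lemma 9.** For an integer $D$ with $D=1$ or $D\ge\alpha$, there are $D$-matched continuous densities $\mu_\pm$ such that
$$\Bigl|\int f(x)(\mu_+-\mu_-)\Bigr|\ge cD^{-2\alpha},\qquad \int x^\beta\mu_\pm\le CD^{-2\beta}\quad(\beta\in\{\alpha,2\}).$$

*Proof.* Take $s=\lceil\alpha\rceil+2$, $d=\lceil D/s\rceil$ and $K=J_d^s/\int J_d^s$. Then $K$ has degree less than $D$ and nonnegative Fourier coefficients. By (5), $\int J_d^s\asymp1/d$ and $\int x^\beta K\le CD^{-2\beta}$. In particular, $\sum_j\widehat K(j)=K(0)\asymp D$.

Set $\mu_\pm=K(\theta)(1\pm\cos2D\theta)$. The function $K\cos2D\theta$ has only frequencies $D<|k|<3D$. So $\mu_\pm$ are $D$-matched probability densities, bounded by $2K$. Finally,
$$\int f(x)(\mu_+-\mu_-)=2\sum_{|j|<D}\widehat K(j)\,c_{2D+j}.$$
By (4), this has magnitude at least $cD^{-2\alpha}$. ∎

## 4. The upper bound

The next lemma is a positive semidefinite version of the deflation step of [1]. We give a direct proof.

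**Lemma 10.** Fix $a>0$ and put $\eta=n^{-a}$. Let $M\succeq0$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and let $1\le k<n$. With $O_a(k\log n)$ queries one can compute an orthogonal projector $R$, the matrix $RMR$, and a number $L$ with the following property. With probability at least $0.9$, the matrix $B=(I-R)M(I-R)$ satisfies
$$\|M-RMR-B\|\le\eta\lambda_1,\qquad \|B\|\le L\le16(\lambda_{k+1}+\eta\lambda_1).$$

*Proof.* The case $M=0$ is trivial. The procedure commutes with scaling, so assume $\lambda_1=1$. Put $\tau=\eta^5/(4n)$. Let $G$ be an $n\times k$ standard Gaussian matrix, and let $\Pi$ project onto the range of $M^sG$, where $s=\lceil C_a\log n\rceil$. Let $E$ be the spectral projector of $M$ for eigenvalues greater than $2\lambda_{k+1}$.

In an eigenbasis of $M$, split $G$ into its first $k$ rows $G_1$ and the remaining rows $G_2$. We have $\Pr[\sigma_{\min}(G_1)\le u/\sqrt k]\le Cu$ [18]. With Markov's inequality for $\|G_2\|_F$, this gives $\|G_2G_1^{-1}\|\le Cn^2$ with probability at least $0.95$.

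On this event, if $\lambda_i>2\lambda_{k+1}$, the vector $\lambda_i^{-s}M^sGG_1^{-1}e_i$ is within $C2^{-s}n^2$ of the $i$th eigenvector. Hence
$$\|(I-\Pi)E\|\le\tau.$$

With $k$ more queries, compute orthonormal eigenpairs $(\vartheta,z)$ of the compression of $M$ to the range of $\Pi$. Keep those with $\|Mz-\vartheta z\|\le\eta\vartheta/\sqrt n$, and let $R$ project onto their span. Then $\|M-RMR-B\|=\|(I-R)MR\|\le\eta$.

We claim that every pair with $\vartheta\ge\Lambda:=2\lambda_{k+1}+\eta$ is kept. Put $y=(I-E)z$. The residual $(\vartheta-M)z$ is orthogonal to the range of $\Pi$, and $(I-\Pi)y=-(I-\Pi)Ez$. Therefore
$$\eta\|y\|^2\le\langle y,(\vartheta-M)z\rangle=\langle(I-\Pi)y,(\vartheta-M)z\rangle\le\tau.$$
It follows that
$$\|Mz-\vartheta z\|=\|(I-\Pi)(EMz+My)\|\le\tau+\sqrt{\tau/\eta}\le\eta^2/\sqrt n,$$
which proves the claim.

If a unit vector $v$ is orthogonal to the range of $R$, then $\Pi v$ lies in the span of the discarded vectors. So $\|M^{1/2}\Pi v\|^2\le\Lambda$. Also $\|M^{1/2}(I-\Pi)v\|^2\le2\lambda_{k+1}+\tau^2\le\Lambda$. Thus $\|B\|\le4\Lambda$.

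Finally, $O(\log n)$ steps of the randomized power method give a value in $[\|B\|/2,\|B\|]$ with probability at least $0.95$ [19]. Let $L$ be twice this value. ∎

**Proof of the upper bound in Theorem 1.** Problem (S) reduces to (P) with $M=A^TA$, changing $\varepsilon$ by a constant factor. In (E), put $M=\rho$. Write $\Sigma=\operatorname{tr}M^\alpha$, which equals $1$ in (E). It suffices to estimate $\operatorname{tr}f(M)$ to within $\varepsilon\Sigma$.

Let $k=2^J$ be the least power of two with
$$k\ge C_1\bigl((n/\varepsilon)^{1/(2\alpha+1)}+1/\varepsilon\bigr),$$
where $C_1$ is a large constant. If $k\log n\ge n$, read the whole matrix with $n$ queries. Otherwise $k<n$ and $\varepsilon\ge(\log n)/n$.

*Deflation.* Apply Lemma 10. By Weyl's inequality and Hölder continuity of $f$,
$$|\operatorname{tr}f(M)-\operatorname{tr}f(RMR)-\operatorname{tr}f(B)|\le Cn\eta^{\min\{\alpha,1/2\}}\Sigma.$$
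Choose $a$ so that this is at most $\varepsilon\Sigma/3$ and $\eta^\alpha\le1/n$. We know $\operatorname{tr}f(RMR)$, so we are done if $L=0$.

Otherwise put $X=4B/L$ and $\ell=(L/4)^\alpha$. The spectrum of $X$ lies in $[0,4]$. Since $\lambda_{k+1}^\alpha\le\Sigma/k$, and by interlacing,
$$\ell\le C\Sigma/k,\qquad \ell\operatorname{tr}X^\alpha=\operatorname{tr}B^\alpha\le\Sigma.\tag{6}$$
For powers, $\operatorname{tr}f(B)=\ell\operatorname{tr}f(X)$. For entropy there is an extra term $(\log\ell)\operatorname{tr}B$, which is known because $\operatorname{tr}B=1-\operatorname{tr}RMR$. It remains to estimate $\ell\operatorname{tr}f(X)$.

*Moments.* Put $g_0=P_1$ and $g_j=P_{2^j}-P_{2^{j-1}}$ for $1\le j\le J$. Estimate $\ell\operatorname{tr}g_j(X)$ by averaging $\ell\,u^Tg_j(X)u$ over $k/2^j$ independent standard Gaussian vectors $u$. Add these estimates. Each level costs $O(k)$ queries, so the total is $O(k\log n)$.

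The mean is $\ell\operatorname{tr}P_k(X)$. By Lemma 8 and (6), the bias is at most
$$Cn\ell k^{-2\alpha}\le C\Sigma nk^{-1-2\alpha}\le C\varepsilon\Sigma/C_1.$$

Lemma 8 also gives $g_j(x)^2\le C2^{-2\alpha j}x^\alpha$. By (6), $\|\ell g_j(X)\|_F^2\le C2^{-2\alpha j}\Sigma^2/k$. A Gaussian quadratic form has variance twice the squared Frobenius norm, so the total variance is at most
$$\frac{C\Sigma^2}{k^2}\sum_{j=0}^J2^{(1-2\alpha)j}.$$
For $\alpha>1/2$ this is at most $C\Sigma^2/k^2$. For $\alpha\le1/2$ it is at most $C\Sigma^2k^{-1-2\alpha}\log n$. Both are at most $C\varepsilon^2\Sigma^2/C_1$, using $\varepsilon\ge(\log n)/n$ in the second case. For large $C_1$, Chebyshev's inequality completes the proof. ∎

## 5. The lower bound in Theorem 1

For bounded $n$ the claim is trivial, since at least one query is needed. Assume $n$ is large.

We use the identity $\mathbb E[\operatorname{tr}W^j\,\overline{\operatorname{tr}W^k}]=\delta_{jk}\min\{|k|,d\}$, valid for Haar $W\in\mathrm U(d)$ and nonzero integers $j,k$ [20]. For a real continuous function $\phi$ on the circle, it gives
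$$\operatorname{Var}\operatorname{tr}\phi(W)=\sum_k\min\{|k|,d\}\,|\widehat\phi(k)|^2.\tag{7}$$
By (4), this is $O(1)$ for $\phi=f(x(\theta))$.

### 5.1 The hard instances

Let $b>0$ be a small constant, suppose $\varepsilon\le b$, and put $h=(n/\varepsilon)^{1/(2\alpha+1)}$.

- **Case 1: $h\le1/\varepsilon$.** Take $D=1$, $m=\lceil1/b\rceil$ and $N=\lfloor b\min\{n,1/\varepsilon\}\rfloor$.
- **Case 2: $h>1/\varepsilon$.** Take $m=\lfloor n/4\rfloor$ and $N=D=\lfloor b\min\{n,h\}\rfloor$.

In both cases $N\ge b\mathcal Q/4$ and $3N+2m\le n$. Also $N\to\infty$ as $n\to\infty$, uniformly in $\varepsilon$.

Put $\Delta=mD^{-2\alpha}$. In Case 1, $\Delta\ge1/b$ and $\varepsilon N\le b$. In Case 2, $\Delta\ge\varepsilon h/(8b^{2\alpha})$, where $\varepsilon h>1$, and $\varepsilon N\le b\varepsilon h$. So in both cases $\Delta\ge1$ and
$$\sqrt\Delta+\varepsilon(N+\Delta)\le\omega(b)\,\Delta,\qquad\text{where }\omega(b)\to0\text{ as }b\to0.\tag{8}$$

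Take $\mu_\pm$ from Lemma 9 and draw $U\sim\mathcal U(N,m,\mu_\pm)$. Regard $I-U$ as a real matrix of twice the dimension, and pad it with zeros to obtain $A\in\mathbb R^{n\times n}$. Put $M=A^TA$. Each eigenvalue $e^{i\theta}$ of $U$ contributes the eigenvalue $x(\theta)$ twice to $M$. A query to $A$, $A^T$ or $M$ costs at most two queries to $U$ or $U^*$.

Let $e_\pm$ be the two means of $\operatorname{tr}f(M)$. By Lemma 9, (7) and $f^2\le Cx^\alpha$,
$$|e_+-e_-|\ge c\Delta,\qquad \operatorname{Var}\operatorname{tr}f(M)\le C\Delta,\qquad \mathbb E\operatorname{tr}M^\alpha\le C(N+\Delta).\tag{9}$$
These constants do not depend on $b$.

The *advantage* of a test is the absolute difference of its acceptance probabilities under the two signs. Apply part 1 of Theorem 3 in Case 1, and part 2 in Case 2. For a small constant $c_b>0$,
$$\text{every test using }q\le c_bN/\log n\text{ queries to }A,A^T\text{ or }M\text{ has advantage at most }0.1.\tag{10}$$

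### 5.2 Schatten norms and powers

An algorithm for (S) or (P) estimates $\operatorname{tr}M^\alpha$ to relative error $C\varepsilon$. By (9) and Chebyshev's inequality, with probability at least $0.6$ this estimate lies within $C(\sqrt\Delta+\varepsilon(N+\Delta))$ of the correct mean $e_\pm$.

Choose $b$ small. By (8), this distance is less than $|e_+-e_-|/2$. Thresholding at the midpoint therefore has advantage at least $0.2$. By (10), the algorithm needs $\Omega(\mathcal Q/\log n)$ queries. ∎

### 5.3 Entropy

The input must now have trace exactly one. Dividing $M$ by its trace could leak information. Instead we add a block that absorbs the fluctuation of the trace.

Let $G$ be a symmetric $N\times N$ matrix with independent centered Gaussian entries on and above the diagonal. The variances are $2/N$ on the diagonal and $1/N$ off it. Define
$$G_0=G-\frac{\operatorname{tr}G}{N}I,\qquad B_\delta=\Bigl(4+\frac\delta N\Bigr)I+G_0.$$
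Then $\operatorname{tr}B_\delta=4N+\delta$.

**Lemma 11.** With $q\le N/2$ queries, no test distinguishes $B_\delta$ from $B_0$ with advantage greater than $|\delta|\sqrt{q/N}$.

*Proof.* Assume the test is deterministic and its queries are orthonormal. We claim that, given the transcript, the compression of the input to the unqueried $d$-dimensional space is $(s/d)I$ plus a traceless Gaussian orthogonal ensemble at the same variance scale. Here $s$ is the total trace minus the observed diagonal entries.

This holds initially. By orthogonal invariance, we may take the next query to be the first basis vector of that space. It reveals a diagonal entry $u\sim\mathcal N(s/d,\frac2N(1-\frac1d))$, and independent off-diagonal entries whose law does not depend on $s$. Given these, the remaining block has the claimed form with trace $s-u$. This proves the claim by induction.

For a common transcript, the values of $s$ under the two inputs differ by $\delta$. So each query contributes Kullback–Leibler divergence
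$$\frac{N\delta^2}{4d(d-1)}\le\frac{\delta^2}N.$$
Apply the chain rule and Pinsker's inequality. ∎

Take $\alpha=1$ in Section 5.1. Since $\mu_\pm$ are $1$-matched, $\mathbb E\operatorname{tr}M$ is the same under both signs. Define
$$\delta=\mathbb E\operatorname{tr}M-\operatorname{tr}M,\qquad t=\mathbb E\operatorname{tr}M+4N,\qquad \rho=(M\oplus B_\delta)/t,$$
where $B_\delta$ replaces $N$ of the padding coordinates. Then $\operatorname{tr}\rho=1$. The number $t$ is deterministic, and $t\le C(N+\Delta)$.

By (7) and Lemma 9,
$$\mathbb E\delta^2\le C(1+mD^{-4})\le C\Delta.$$
Also $\mathbb E\delta^2\le C_b$, because $m$ is constant in Case 1 and $D\ge bn^{1/3}/2$ in Case 2.

The standard norm bound for Gaussian matrices gives $\|G_0\|\le5/2$ with probability $1-o(1)$. So, with probability $1-o(1)$, the spectrum of $B_\delta$ lies in $[1,7]$ and $\rho$ is an admissible input. On other inputs we stop the algorithm at its query budget.

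Let $\tilde f$ be a Lipschitz function on $\mathbb R$ that equals $f$ on $[1,7]$. By the Hoffman–Wielandt inequality, $\operatorname{tr}\tilde f$ is $C\sqrt N$-Lipschitz in Frobenius norm. The Gaussian Poincaré inequality then gives $\operatorname{Var}\operatorname{tr}\tilde f(B_0)\le C$. Moreover,
$$|\operatorname{tr}\tilde f(B_\delta)-\operatorname{tr}\tilde f(B_0)|\le C|\delta|.$$

For admissible $\rho$ we have $tH(\rho)=t\log t-\operatorname{tr}f(M)-\operatorname{tr}f(B_\delta)$. Hence, with probability at least $0.95$, $\rho$ is admissible and $tH(\rho)$ is within $C\sqrt\Delta$ of
$$t\log t-\mathbb E\operatorname{tr}\tilde f(B_0)-e_\pm.$$
An algorithm for (E) estimates $tH(\rho)$ to within $\varepsilon t\le C\varepsilon(N+\Delta)$. By (8) and (9), thresholding again has advantage at least $0.2$ when $b$ is small.

Suppose the algorithm uses $q\le c_bN/\log n$ queries. Condition on $M$ and apply Lemma 11. Replacing $B_\delta$ by $B_0$ changes each acceptance probability by at most $\mathbb E|\delta|\sqrt{q/N}=o(1)$. The block $B_0$ is independent of $M$, so the resulting test can be simulated with $q$ queries to $M$. This contradicts (10), and Theorem 1 is proved. ∎

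## 6. Proof of Theorem 2

Put $p=2\alpha$ and $\phi(\theta)=|1-e^{i\theta}|^p$. Fix $R\ge1$, and let
$$v_D=\max\Bigl\{\int\phi\,d\mu_+-R\int\phi\,d\mu_-:\ \mu_\pm\text{ are }D\text{-matched probability measures}\Bigr\}.$$
Taking both measures to be the point mass at $0$ shows that $v_D\ge0$. We claim that $\liminf_DD^pv_D>0$.

By the minimax theorem,
$$v_D=\inf_P\bigl[\max(\phi-P)+\max(P-R\phi)\bigr],$$
where $P$ ranges over real trigonometric polynomials of degree at most $D$. After adding a constant to a near-minimizer, we obtain such a polynomial with
$$\phi\le P\le R\phi+v_D+D^{-p-1}.$$

Suppose $D^pv_D\to0$ along a subsequence. Along it, the functions $F_D(u)=D^pP(u/D)$ satisfy, uniformly on $\mathbb R$,
$$D^p\phi(u/D)\le F_D(u)\le R|u|^p+o(1).$$
So the entire functions $F_D(u)(\sin u/u)^{\lceil p\rceil}$ are uniformly bounded on $\mathbb R$. They have exponential type at most $\lceil p\rceil+1$. Bernstein's inequality bounds each of their derivatives uniformly in $D$.

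By Arzelà–Ascoli, a subsequence of $F_D$ converges on $[-1,1]$ to a smooth function $F$ with
$$|u|^p\le F(u)\le R|u|^p.$$
The first nonzero Taylor term of $F$ at $0$ must have order $p$. Since $F\ge0$, that order is even. But $p$ is not an even integer, so the claim follows.

Convolve a maximizing pair with a common narrow continuous bump. For all large $D$, this gives $D$-matched continuous densities with
$$\int\phi\,\mu_+\ge R\int\phi\,\mu_-+c_RD^{-p}.$$

Build $A$ and $M$ from these densities as in Section 5.1, with $m=\lfloor n/4\rfloor$ and $N=D=\lfloor bn^{1/(p+1)}\rfloor$. The Haar block contributes $\Theta(N)$ to each mean $e_\pm$ of $\operatorname{tr}M^\alpha$. For small $b$, the quantity $c_RmD^{-p}$ exceeds $R$ times this contribution. Hence $e_+\ge Re_-$.

Since $\phi^2\le2^p\phi$, equation (7) shows that the two variances are at most $C(1+e_\pm)$. Both means tend to infinity. So $\operatorname{tr}M^\alpha/e_\pm\to1$ in probability.

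Choose $R$ large in terms of the approximation factor. The algorithm then distinguishes the two signs with advantage at least $0.2$. Part 2 of Theorem 3 forces $q=\Omega(N/\log n)$. ∎

## 7. General spectral sums

Theorem 3 also removes the requirement $n\gtrsim t^6$ from the general lower bound of [9], at the cost of a logarithm.

**Corollary 12.** Let $g:[-1,1]\to[-1,1]$ be continuous. Suppose every polynomial of degree at most $t$ has uniform distance at least $\gamma>0$ from $g$. If $n\ge C/\gamma^2$, then estimating $\operatorname{tr}g(A)$ to within $\gamma n/10$, for symmetric $A$ with $\|A\|\le1$, requires $\Omega(\min\{t,n\}/\log n)$ queries.

*Proof.* By Hahn–Banach duality, there are two probability measures on $[-1,1]$ with equal moments through degree $t$ whose integrals of $g$ differ by at least $2\gamma$. Lift them to even measures on the circle through $\cos\theta$, and convolve with a common narrow bump. This gives $t$-matched continuous densities with a gap of at least $\gamma$.

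Take $N=m=\lfloor n/4\rfloor$, and let $A$ be the real form of $(U+U^*)/2$, padded with zeros. The two means of $\operatorname{tr}g(A)$ differ by at least $2m\gamma\ge0.4\gamma n$. By (7), both variances are $O(n)$. Chebyshev's inequality and part 2 of Theorem 3 finish the proof. ∎

For example, $g(x)=\cos(\pi(t+1)x)$ has $\gamma=1$ by equioscillation, and it is $\pi(t+1)$-Lipschitz. So spectral density estimation to Wasserstein error $\varepsilon\|A\|$ needs $\Omega(\min\{n,1/\varepsilon\}/\log n)$ queries, for all large $n$ and small $\varepsilon$. Up to the logarithm, this extends the lower bound of [10] to the range $1/n\ll\varepsilon\ll n^{-1/6}$ left open there.
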